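\documentclass[12pt,a4paper]{amsart}
\usepackage{fullpage,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\hh}{\hat{h}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\dia}[1]{\langle #1\rangle}
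\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Lehmer's problem for abelian varieties \\ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Abelian variety, canonical height, Lehmer's problem, function field}
\subjclass[2020]{Primary 11G50; Secondary 11G10, 14G40, 14K15}

\begin{abstract}
  Let $K$ be the function field of a complex curve. We prove the
  conjectured lower bound $c/[K(P):K]$ for the nonzero canonical heights
  of algebraic points~$P$ on every abelian variety over~$K$ that has a
  fiber with complex multiplication, and on every abelian surface
  over~$K$ whose endomorphism ring is larger than~$\Z$.
\end{abstract}

\maketitle

\section{Introduction}

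Let $K$ be the function field of a smooth projective curve~$B$ over an
algebraically closed field~$k$, and let $A$ be an abelian variety
over~$K$. A symmetric ample line bundle~$L$ on~$A$ determines a canonical
height~$\hh$ on~$A(\bar K)$. Dividing a point by large integers produces
arbitrarily small positive heights, at the price of large fields of
definition. Lehmer's problem asks how high this price must be.

\begin{definition}
  For $P \in A(\bar K)$ we set
  \[ \delta(P) = [K(P):K]\,\hh(P) . \]
  We say that $A$ has the \emph{Lehmer property} if there is $c > 0$ such
  that $\delta(P) \ge c$ whenever $\delta(P) \ne 0$.
\end{definition}

When $A$ has no isotrivial isogeny factor, the points with $\delta(P) = 0$
are the torsion points, by the theorem of Lang and N\'eron
\cite[Ch.~6]{Lang}. The analogue of Lehmer's conjecture predicts that
every~$A$ has the Lehmer property.

For non-isotrivial elliptic curves, Hindry and Silverman~\cite{HS} proved
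that non-torsion points satisfy
\[ \hh(P) \ge c\,[K(P):K]^{-2} ; \]
Silverman~\cite{Sil} gave an explicit constant. Looper and
Silverman~\cite{LS} obtained the exponent~$2$ for a certain part of the
canonical height on abelian surfaces. Looper and Yap~\cite{LY} treat the
complementary question of uniformity in~$A$. Over number fields, bounds with
the expected exponent up to logarithms are due to Dobrowolski~\cite{Dob}
for the multiplicative group, and to Laurent~\cite{Lau} and David and
Hindry~\cite{DH} in the presence of complex multiplication. Recently
Mello~\cite{Mel} used a supersingular prime to reach the exponent one for
elliptic curves.

Our main result gives the conjectured inequality for a large class of
abelian varieties of arbitrary dimension. By a \emph{fiber} of~$A$ we mean
its reduction at a place of potentially good reduction.

\begin{theorem} \label{thm:main}
  Let $k = \C$. Then $A$ has the Lehmer property in each of the following
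  cases.
  \begin{enumerate}[\upshape(a)]
    \item Some fiber of~$A$ has complex multiplication.
    \item $\dim A = 2$ and $\End(A_{\bar K}) \ne \Z$.
  \end{enumerate}
\end{theorem}

Part~(a) places no condition on the monodromy or on the bad fibers.
It applies, for instance, to all isogeny factors of the Jacobian of
$y^n = x^m + t f(x) + 1$ over~$\C(t)$, where $\deg f < m$. It is a special
case of Theorem~\ref{thm:general} below.

\begin{definition} \label{def:ss}
  Let $k = \C$. We say that $A$ has \emph{supersingular specializations}
  if the following holds after a finite extension of~$K$. There is an
  abelian scheme over an open subset of~$B$ with generic fiber~$A$, and a
  model of it over a finitely generated ring $R_0 \subset \C$, such that
  the closed points of~$\Spec R_0$ above which the model has a
  supersingular fiber are Zariski dense.
\end{definition}

This property is preserved when $R_0$ or~$K$ is enlarged, and it passes
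to isogeny factors. It holds as soon as one fiber of~$A$ is defined over
a number field and has infinitely many supersingular primes. A CM~fiber
is of this kind: by the Shimura--Taniyama formula, it suffices to take
primes whose Frobenius is complex conjugation on the normal closure of the
CM~fields involved. By Elkies~\cite{Elk}, so is a fiber isogenous to a
power of an elliptic curve over~$\Q$.

\begin{theorem} \label{thm:general}
  Let $k = \C$. If $A$ has supersingular specializations, then $A$ has the
  Lehmer property.
\end{theorem}

The proof goes through the following statement in positive characteristic.
We will need it for all algebraic points, including inseparable ones.

\begin{theorem} \label{thm:charp}
  Let $K_0$ be a function field in one variable with finite constant
  field~$\F_q$, and let $A$ be an abelian variety over~$K_0$ with a
  supersingular fiber. For every algebraically closed field
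  $k \supset \F_q$, the variety~$A$ has the Lehmer property over $K_0 k$,
  with a constant independent of~$k$.
\end{theorem}

\subsection*{The strategy}

The argument for Theorem~\ref{thm:charp} is in the tradition of
Dobrowolski. On a supersingular fiber, a power of Frobenius is
multiplication by an integer~$n$. Consequently the points $n^i P$, twisted
by Frobenius on the constants, are congruent to high order at this place.
An interpolation determinant shows that points with small~$\delta$ cannot
be so close together.

Now let $k = \C$ and suppose that $\delta(P)$ is positive and very small.
We reduce modulo a prime~$p$ chosen in terms of~$A$ alone. The curve on
which $P$ is defined may have arbitrarily bad reduction at~$p$, but heights
can only drop under reduction. So Theorem~\ref{thm:charp} shows that $P$
reduces to a collection of torsion points, and the real task is to exclude
this.

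To do so, we apply an endomorphism that sends some of these torsion points
to zero. The zero section has negative normal bundle, and this forces the
special fiber to contain many vertical curves through the origin.
Multiplication by powers of~$p$ raises their multiplicities, which leads to
a lower bound for the height (Proposition~\ref{prop:rigid}). The bound is
strong enough because torsion points in dimension at least two have large
degree compared with the size of an endomorphism that kills them.

Elliptic factors escape this count. For them we combine Hecke
correspondences with the gonality of modular curves, a technique of
Derickx, Kamienny, Stein and Stoll \cite[Props.~2.4 and~7.1]{DKSS}.

\subsection*{The structure of the paper}

Section~\ref{sec:prelim} collects what we need about heights.
Theorem~\ref{thm:charp} is proved in Section~\ref{sec:charp}, and elliptic
curves are dealt with in Section~\ref{sec:elliptic}. In
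Section~\ref{sec:torsion} we choose~$p$ and bound the degrees of torsion
points from below. Section~\ref{sec:reduction} treats points with torsion
reduction and completes the proofs.

\subsection*{What is not proved?}

We do not obtain the Lehmer property for all~$A$. For a curve in the moduli
space of abelian varieties that is defined over a number field, we do not
know whether Definition~\ref{def:ss} is always satisfied. Nor do we
approach the exponent~$1/\dim A$ suggested by~\cite{DH} for simple~$A$,
since the reduction step works only when $\delta(P)$ is below a constant.

\section{Preliminaries on heights} \label{sec:prelim}

Implied constants may depend on~$A$, $L$ and auxiliary choices, but never
on the point~$P$. For a finite extension $K' = k(Z)$ of~$K$, we write
$\hh_{K'} = [K':K]\,\hh$. Thus $\delta(P) \le \hh_{K'}(P)$ for
$P \in A(K')$, with equality when $K' = K(P)$. If $H$ is a line bundle
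extending~$L$ on a projective model of~$A$ over~$B$, then
\begin{equation} \label{eq:naive}
  \deg P^* H = \hh_{K'}(P) + O([K':K]) \qquad \text{for $P \in A(K')$.}
\end{equation}
The implied constant does not change when $k$ is enlarged.

\begin{lemma} \label{lem:formal}
  The Lehmer property is independent of~$L$, and it holds over~$K$ if and
  only if it holds over a given finite extension of~$K$. It holds if $A$
  has potentially good reduction everywhere, or if $A$ is isogenous to a
  product of varieties with the Lehmer property.
\end{lemma}

\begin{proof}
  Changing $L$ or extending~$K$ changes~$\delta$ by a bounded factor.
  On an abelian scheme over~$B$, the number~$\delta(P)$ is the degree of
  the pull-back of the rigidified extension of~$L$, hence an integer.
  For the last claim, note that $\delta(f(P)) \ll \delta(P)$ for a fixed
  homomorphism~$f$, and that a point of positive height has positive height
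  in at least one factor.
\end{proof}

For a place~$w$ of a finite extension~$K'$ of~$K$, let
$|f|_w = \exp(-\ord_w f)$. We rigidify~$L$ and give it its canonical
norms~$\|\cdot\|_w$; see \cite[\S9.5]{BG}. The isomorphisms
$[r]^* L \cong L^{r^2}$ are isometries. At a place of good reduction, the
norm is defined by the rigidified extension of~$L$. For $P \in A(K')$ and a
nonzero element~$s$ of the fiber of~$L$ at~$P$,
\begin{equation} \label{eq:local}
  \hh_{K'}(P) = -\sum_w \log \|s\|_w .
\end{equation}
For a global section~$s$, the symbol $\|s\|_w$ denotes the supremum norm.

The next lemma is a form of the principle that spaces of theta functions
are semistable; compare Bost~\cite{Bost}. The point is that $C_0$ does not
depend on~$r$.

\begin{lemma} \label{lem:theta}
  Assume that $A$ is semistable. Let $v$ be a place of good reduction, and
  let $\ell$ be a prime that is invertible in~$k$ and does not
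  divide~$\deg L$. There is an integer~$C_0$ such that, for every power~$r$
  of~$\ell$, the space $H^0(A, L^{r^2})$ is spanned over~$K$ by
  sections~$s$ with
  \[ \|s\|_v \le \exp(C_0) \qquad\text{and}\qquad
     \|s\|_w \le 1 \quad \text{for $w \ne v$.} \]
\end{lemma}

\begin{proof}
  Let $K' = K(A[r])$ and $d = [K':K]$. This extension is unramified at the
  good places and tame at the others, so its genus~$g'$ is~$O(d)$.
  The sheaf $[r]_* \cO_A$ is the sum of the line bundles
  $t_a^* L \otimes L^{-1}$ for $a \in A[r]$. Hence
  $H^0(A_{K'}, L^{r^2})$ is spanned by the sections
  $s' = [r]^* t_a^* s$, where $s$ runs through a fixed basis
  of~$H^0(A,L)$. Here we use an isomorphism
  $[r]^* t_a^* L \cong L^{r^2}$. The $r^2$-th powers of its two sides are
  isometric, because $[r] \circ t_a = [r]$. So this isomorphism scales the
  norms by constants whose product is~$1$, and
  $\sum_w \log \|s'\|_w = O(d)$.

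  Consider the $f \in K'$ such that $\|f s'\|_w \le \exp(C_0)$ for
  $w \mid v$ and $\|f s'\|_w \le 1$ otherwise. They form the Riemann--Roch
  space of a divisor~$M$ of degree $C_0 d + O(d)$, since rounding is needed
  only above the bad places. If $C_0$ is large enough, then
  $\deg M - d > 2g' - 2$. The space then surjects onto the restriction
  of~$\cO(M)$ to the fiber over~$v$, so it spans $K'$ over~$K$. As $K'/K$
  is separable, the traces $\Tr_{K'/K}(f s')$ span $H^0(A, L^{r^2})$. They
  satisfy the required bounds by the ultrametric inequality.
\end{proof}

\section{Supersingular fibers in characteristic \texorpdfstring{$p$}{p}}
\label{sec:charp}

We work in the setting of Theorem~\ref{thm:charp}, with $K = K_0 k$. After
finite extensions, we may assume that $A$ is semistable, that $L$ is very
ample and defined over~$K_0$, and that there is an $\F_q$-rational
place~$v$ of good reduction at which the Frobenius endomorphism of the
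fiber is multiplication by $n = \sqrt{q}$. We fix a uniformizer $t \in K_0$
at~$v$. Let $\cO_v \subset K$ be the local ring, and let $(\cA, \cL)$ be
the abelian scheme over~$\cO_v$ with its rigidified line bundle. We take
$\ell$ and~$C_0$ as in Lemma~\ref{lem:theta}; they can be chosen
independently of~$k$.

Let $S$ be a nonempty finite set of closed points of~$A$, of total
degree~$N$, and let $m$ be the least even power of~$\ell$ with $m \ge N$.
Each $Q \in S$ extends to a point of~$\cA$ over the integral closure
of~$\cO_v$ in~$K(Q)$. This gives an evaluation map
\[ V = H^0(\cA, \cL^m) \longrightarrow W = \bigoplus_{Q \in S} Q^* \cL^m , \]
whose target is a free $\cO_v$-module of rank~$N$. A subscheme of length~$N$
of projective space imposes independent conditions on forms of degree~$m$,
so the cokernel has finite length. We denote this length by~$\iota(S)$.

\begin{lemma} \label{lem:upper}
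  Let $C_1 = C_0 + g_B$, where $g_B$ is the genus of~$B$. Then
  \[ \iota(S) \le N \Bigl(C_1 + \ell^2 \sum_{Q \in S} \delta(Q)\Bigr) . \]
\end{lemma}

\begin{proof}
  For $Q \in S$, the vectors of norm at most~$1$ in the fiber of~$L^m$
  at~$Q$ define a line bundle on the smooth curve with function
  field~$K(Q)$. Its degree is at most $m \delta(Q)$ by~\eqref{eq:local}.
  Let $\cW$ be the sum of the direct images of these bundles on~$B$. Its
  stalk at~$v$ is~$W$, and Riemann--Roch gives
  $\deg \cW \le m \sum_Q \delta(Q) + N g_B$.

  Choose $N$ sections as in Lemma~\ref{lem:theta} whose values on~$S$ are
  linearly independent over~$K$. Their determinant is a nonzero rational
  section of~$\det \cW$. It is regular away from~$v$ and has order at least
  $\iota(S) - C_0 N$ at~$v$. The claim follows, since $m \le \ell^2 N$.
\end{proof}

We now construct sets for which $\iota(S)$ is large. Let $\sigma$ be the
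automorphism of~$K$ that fixes~$K_0$ and is the $q$-th power map on~$k$, and
extend it to~$\bar K$. It fixes the place~$v$ and preserves heights and
degrees. For a point~$P$ with $\hh(P) > 0$, set
\[ P_i = \sigma^{-i}(n^i P) \qquad\text{and}\qquad D_i = [K(P_i):K] . \]
Then $D_{i+1} \le D_i$ and $\hh(P_i) = q^i \hh(P)$. In particular, the
$P_i$ define distinct closed points of~$A$.

\begin{lemma} \label{lem:lower}
  Let $j \ge a \ge 1$ be integers with $D_j \ge 4 a q^{a-j} D_0$, and let
  $S = \{P_j, \ldots, P_{j+3}\}$. Then $\iota(S) \ge aN/2$.
\end{lemma}

\begin{proof}
  Let $\psi$ be the endomorphism of the ring
  $\bigoplus_{\mu \ge 0} H^0(\cA, \cL^\mu)$ obtained by composing $[n]^*$
  with the action of~$\sigma$ on coefficients. It multiplies degrees
  by~$q$, fixes~$t$, and satisfies $\psi(s) \equiv s^q \bmod t$.
  So we can define
  \[ \partial s = \bigl(\psi(s) - s^q\bigr)/t . \]
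  This map is additive, and $\partial(cs) = c^q \partial s$ for $c \in k$.
  As in the theory of Witt vectors, $\psi^i(s)$ is a sum of terms
  \begin{equation} \label{eq:terms}
    t^h (\partial^b s)^{q^{i-b}} \qquad\text{with $0 \le b \le i$ and $h \ge b$.}
  \end{equation}
  This follows by induction, because $\psi$ sends such a term to
  \[ t^h (\partial^b s)^{q^{i+1-b}} + t^{h + q^{i-b}} (\partial^{b+1} s)^{q^{i-b}} . \]

  Let $T$ be the set of points of the special fiber to which $P$ reduces at
  the places of~$K(P)$ above~$v$. Since $[n]$ and~$\sigma$ agree on the
  $k$-points of that fiber, each~$P_i$ has the same set of reductions. Hence
  $\#T \le D_i$ for all~$i$, and so $\#T \le N/4$.

  Put $\eta = a q^{a-j}$. Call a section~$s$ of a power of~$\cL$
  \emph{small} if $\ord_w s(P) \ge \eta \ord_w t$ for all places $w \mid v$
  of~$K(P)$. To make a section small, we first require it to vanish on~$T$
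  and then impose at most $\eta \ord_w t$ further $k$-linear conditions
  at each~$w$. So the small sections form a $k$-subspace of codimension
  at most
  \[ \#T + \eta D_0 \le N/4 + D_j/4 \le N/2 . \]
  Let $V' \subseteq V$ consist of the~$s$ for which
  $s, \partial s, \ldots, \partial^{a-1} s$ are small. Since $k$ is perfect,
  $V'$ is a $k$-subspace of codimension at most $aN/2$.

  Let $s \in V'$ and $i \ge j$. Every term~\eqref{eq:terms} is divisible
  by~$t^a$ at~$P$. For $b \ge a$ this is clear, and for $b < a$ it follows
  from $\eta q^{i-b} \ge a$. Since $(\psi^i s)(P) = \sigma^i(s(P_i))$, we
  see that $V'$ maps into~$t^a W$. Thus the image of~$V$ in~$W/t^a W$ has
  dimension at most~$aN/2$, whereas $\dim_k W/t^a W = aN$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:charp}]
  Take $a = 2C_1 + 2$ and $\Lambda = 4 a q^a$, and let $\hh(P) > 0$. The
  numbers $\delta(P_i) = D_i q^i \hh(P)$ tend to infinity and satisfy
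  $\delta(P_{i+1}) \le q \delta(P_i)$. Let $j$ be the first index with
  $\delta(P_j) \ge \Lambda \delta(P)$. Then $j \ge a$ and
  $D_j \ge 4 a q^{a-j} D_0$. Moreover,
  $\delta(P_i) \le q^4 \Lambda \delta(P)$ for $j \le i \le j+3$.
  Lemmas \ref{lem:upper} and~\ref{lem:lower} now give
  \[ C_1 + 1 = a/2 \le C_1 + 4 \ell^2 q^4 \Lambda\, \delta(P) . \qedhere \]
\end{proof}

We record one more consequence of the supersingular fiber.

\begin{lemma} \label{lem:ramified}
  If $y \in A(\bar K)$ has order~$p^s$, then every place of~$K(y)$
  above~$v$ has ramification index $\gg p^{2s}$.
\end{lemma}

\begin{proof}
  Extend $\ord_v$ to~$\bar K$ in any way. The special fiber has no point of
  order~$p$, so $y$ lies in the formal group. Choose formal
  coordinates~$X_1, X_2, \ldots$ defined over~$K_0$, and set
  $\lambda(y) = \min_i \ord_v X_i(y) > 0$. Since
  $[n]^* X_i - X_i^q$ lies in $t \cdot (X_1, X_2, \ldots)$, we have
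  \[ \lambda(ny) \ge \min\{q \lambda(y),\, \lambda(y) + 1\} . \]
  The function~$\lambda$ is bounded on the nonzero points of~$A[n]$.
  So if $n^i y \ne 0 = n^{i+1} y$, then $\lambda(y) \ll q^{-i} \ll p^{-2s}$.
  The ramification index is at least $1/\lambda(y)$.
\end{proof}

\section{Elliptic factors} \label{sec:elliptic}

From now on $k = \C$.

\begin{proposition} \label{prop:elliptic}
  Every elliptic curve over~$K$ has the Lehmer property.
\end{proposition}

\begin{proof}
  By Lemma~\ref{lem:formal}, it is enough to treat the universal
  curve~$\cE$ over $Y = Y_1(5)$, with $L$ given by the zero section~$O$.
  Let $P$ be a non-torsion point of degree~$D$, and let $Z \subset \cE$ be
  its closure. The divisor $Z + [-1]Z - 2D \cdot O$ is principal on the
  generic fiber. As $Y$ has trivial Picard group, it is the divisor of a
  function~$f$ on~$\cE$.

  Let $\ell$ be a large prime and $M = 5\ell$. The points of exact
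  order~$\ell$ in~$\cE$ form the curve~$Y_1(M)$. The restriction of~$f$ to
  this curve has an effective divisor~$\Delta$ of degree
  \[ \deg \Delta = 2 (\ell P \cdot O)_Y - 2 (P \cdot O)_Y
                 = 2 \ell^2 \delta(P) + O_P(1) . \]
  Here we use~\eqref{eq:naive} and the fact that in characteristic zero the
  intersection multiplicity of $\ell P$ and~$O$ at a fixed place is bounded.
  In particular, $\Delta \ne 0$.

  Consider the Hecke correspondence~$T_2$ and the diamond operators
  on~$X_1(M)$. A cusp is given by a Tate curve with the point
  $\zeta_M^\alpha q^{\gamma/M}$, where $\alpha$ matters only modulo
  $\gcd(\gamma, M)$. The correspondence~$T_2$ sends the cusp
  $(\alpha, \gamma)$ to the divisor
  $(2\alpha, \gamma) + 2 \cdot (\alpha, 2\gamma)$. It therefore acts on this
  cusp as $\dia{a} + 2\dia{2/a}$, where $a \equiv 2$ modulo the primes
  dividing $\gcd(\gamma, M)$ and $a \equiv 1$ modulo the other prime
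  divisors of~$M$. Thus all cusps are killed by the product of commuting
  operators
  \[ \Theta = \prod_a \bigl(T_2 - \dia{a} - 2\dia{2/a}\bigr) , \]
  taken over the four possible~$a$. It follows that $\Theta \Delta$ is a
  principal divisor on~$X_1(M)$.

  Each factor of~$\Theta$ is injective on divisors supported in~$Y_1(M)$,
  by the argument of \cite[Prop.~2.4]{DKSS}, which we recall. Take a
  component of the $2$-isogeny graph that meets the support. Choose a
  point~$y$ of the support above it that is farthest from a fixed vertex
  or, in the CM~case, has maximal $2$-adic conductor. An outward
  $2$-isogeny leads to a point of~$T_2 y$ whose elliptic curve does not
  occur in the support. This point lies in~$T_2 y'$ for no other~$y'$ in
  the support, so it cannot cancel.

  Hence $\Theta \Delta$ is the divisor of a nonconstant function, of degree
  at most $\frac12 \cdot 6^4 \deg \Delta$. By Abramovich~\cite{Abr}, the
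  gonality of a modular curve is at least $7/800$ times the index of its
  group in~$\mathrm{PSL}_2(\Z)$. This index is $12(\ell^2 - 1)$ here.
  Letting $\ell \to \infty$, we obtain $\delta(P) > 1/12500$.
\end{proof}

\section{Degrees of torsion points} \label{sec:torsion}

In this section and the next, until the final proof, $A$ is geometrically
simple of dimension $g \ge 2$, is semistable, and has at least one place of
bad reduction. Let $V$ be the first rational homology of a general fiber
and $\Gamma$ the monodromy group. After a finite extension of~$K$, the
Zariski closure~$G$ of~$\Gamma$ is connected.

By Deligne \cite[\S\S4.2, 4.4]{Del71}, the group~$G$ is semisimple, and
$\End(A) \otimes \Q$ is the algebra of Hodge classes in~$\End_\Gamma(V)$
and contains the center~$F$ of~$\End_\Gamma(V)$. Since $A$ is simple, $F$
is a number field; let $e$ be its degree. The isotypic components
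of~$V_\C$ are the eigenspaces~$V_\tau$ for the embeddings
$\tau \colon F \to \C$, and they are Galois conjugate. We write $W_\tau$
for the irreducible constituent of~$V_\tau$. Replacing $A$ by an isogenous
variety, we assume that the ring of integers~$\cO_F$ acts on~$A$.

The monodromy at a bad place is $1 + \nu$, with $0 \ne \nu \in \Lie G$ and
$\nu^2 = 0$. Being rational, $\nu$ acts nontrivially on every~$W_\tau$. So
$V_\C$ contains no nonzero unitary local system. The Hodge bundle~$\omega$,
that is, the conormal bundle of the zero section of the N\'eron model, is
the sum of an ample bundle and a bundle coming from a unitary local
subsystem \cite{Kol,CD}. Therefore \emph{$\omega$ is ample}.

\begin{lemma} \label{lem:monodromy}
  One of the following holds.
  \begin{enumerate}[\upshape(i)]
    \item The field $F$ is totally real, $e = g$, and
          $G = \Res_{F/\Q} \SL_2$, acting on $V = F^2$.
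    \item The $G$-orbit of a nonzero vector of~$V_\C$ has dimension at
          least~$3$. The dimension is at least~$4$ if the vector has a
          nonzero component in every~$V_\tau$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  We first show that only one simple factor of~$G_\C$ acts nontrivially on
  a given~$W_\tau$; compare \cite[\S1.3]{Del79}. The group~$G$ is normal in
  the generic Mumford--Tate group~\cite{And}. The noncompact simple factors
  of~$G_\R$ are those not centralized by the Hodge cocharacter. This
  cocharacter has only two weights on~$V_\C$, so at most one noncompact
  factor acts on~$W_\tau$.

  A $\Q$-simple factor of~$G$ in which $\nu$ has a nonzero component has no
  compact real factor, and it acts nontrivially on each~$W_\tau$. Any other
  $\Q$-simple factor would therefore be compact over~$\R$. The image
  of~$\Gamma$ in its adjoint group would be discrete, hence finite, which
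  contradicts Zariski density. This proves the assertion.

  The orbit of a nonzero vector in~$W_\tau$ has larger dimension than the
  closed orbit in~$\mathbb{P}(W_\tau)$. The latter is a flag variety, of
  dimension at least~$3$ unless the acting factor has type $\SL_2$
  or~$\SL_3$ and $W_\tau$ is a symmetric power of the standard
  representation or its dual. Since $\nu^2 = 0$, it must then be the first
  power.

  For $\SL_3$, nonzero orbits have dimension~$3$. The dual representation
  occurs as well, because $V$ is symplectic, and the orbit of a nonzero
  vector together with a nonzero covector has dimension~$5$. So (ii) holds.

  For $\SL_2$, the Hodge cocharacter has both its weights on~$W_\tau$, so
  it commutes with~$\End_\Gamma(V)$. This algebra thus equals
  $\End(A) \otimes \Q$, a division algebra, say of dimension~$m^2$ over~$F$.
  Then $\dim_F V = 2m$, and $\nu V$ is a module over it of $F$-dimension~$m$.
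  So $m = 1$. The representations~$W_\tau$ are pairwise non-isomorphic, which
  gives $G = \Res_{F/\Q} \SL_2$. They are self-dual, so the Rosati
  involution fixes~$F$, and $F$ is totally real.
\end{proof}

We refer to case~(i) with $g = 2$ as the \emph{borderline case}.
For a nonzero ideal $\fn \subseteq \cO_F$, let $b(\fn)$ be the smallest
size of the $\Gamma$-orbit of a torsion point with annihilator~$\fn$.

\begin{lemma} \label{lem:orbits}
  In case~\textup{(i)}, we have $b(\fn) \gg \Nm\fn^2$. Outside the
  borderline case,
  \[ \sum_\fn \frac{\Nm\fn^{2/e}}{b(\fn)} < \infty . \]
\end{lemma}

\begin{proof}
  Let $\tilde G$ be the simply connected cover of~$G$. By strong
  approximation \cite[Thm.~5.4]{Nori}, the closure of~$\Gamma$ in the
  automorphism group of the torsion subgroup contains the image of a
  product~$\prod_\ell U_\ell$. Here $U_\ell$ is open in~$\tilde G(\Z_\ell)$
  and equal to it for almost all~$\ell$. In case~(i), this gives
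  $b(\fn) \gg \Nm\fn^2$, and the sum converges when $g \ge 3$.

  In case~(ii), the sum is at most
  $\prod_\ell \sum_\fa \Nm\fa^{2/e}/b_\ell(\fa)$, where $\fa$ runs through
  the ideals of $\ell$-power norm and $b_\ell$ is defined using~$U_\ell$.
  The map $\Lie G \to V$, $X \mapsto Xw$, has rank at least~$3$ for each
  nonzero vector~$w$. By the Nullstellensatz, this remains true modulo
  almost all~$\ell$. For each of the remaining~$\ell$, some $3 \times 3$
  minor has bounded valuation when $w$ is primitive.

  The orbit of a primitive vector modulo~$\ell$ thus has $\gg \ell^3$
  elements, by the Lang--Weil estimate. Its orbit modulo~$\ell^k$ under the
  kernel of reduction has $\gg \ell^{3(k-1)}$ elements, by Hensel's lemma.
  So $b_\ell(\fa) \gg \ell^{3k}$ when $\fa \cap \Z = \ell^k \Z$, uniformly
  in $\ell$ and~$k$. In the same way, the second part of~(ii) gives
  $b_\ell(\ell\cO_F) \gg \ell^4$.

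  For given~$k$, there are $O(k^e)$ ideals~$\fa$, each of norm at
  most~$\ell^{ke}$. Those with $k \ge 2$ contribute $O(\ell^{-2})$, and so
  does $\ell\cO_F$. The other ideals with $k = 1$ have norm at
  most~$\ell^{e-1}$ and contribute $O(\ell^{-1-2/e})$. Hence the product
  converges.
\end{proof}

\subsection*{The choice of the prime}

Assume now that we are in the borderline case or that $A$ has supersingular
specializations. We spread out over a normal finitely generated ring
$R_0 \subset \C$ so as to have the following objects.
\begin{enumerate}[(1)]
  \item A smooth projective model~$\cB$ of~$B$, and a semi-abelian scheme
        $\cG \to \cB$ with $\cO_F$-action that extends~$A$. It is abelian
        outside a union of disjoint sections of~$\cB$ and has constant toric
        rank along each of them.
  \item A projective $\cB$-scheme~$\cX$ containing~$\cG$ as a dense open
        subscheme, with a line bundle~$H$ that is very ample over~$R_0$ and
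        extends~$L$. (For this we replace~$L$ by a power.)
\end{enumerate}
Since ampleness is an open condition, we can also arrange that $\omega$ is
ample on every fiber of~$\cB$.

We fix a closed point of~$\Spec R_0$ above which $\cG$ has a supersingular
fiber. Let $\F_q$ be its residue field and $p$ its characteristic.

In the borderline case, we take any closed point such that $p$ is inert
in~$F$. A supersingular fiber then exists for the following reason. The bad
fibers are tori, since $F$ acts on their character groups. The Hasse
invariant is a section of the ample line bundle $(\det \omega)^{p-1}$ that
does not vanish at these fibers, so it vanishes at a good place. The
$p$-rank there is less than~$2$, and it is even because
$\cO_F/p = \F_{p^2}$. An abelian surface of $p$-rank zero is supersingular.

For an algebraically closed field $\kappa \supset \F_q$, we write
$B_\kappa$, $K_\kappa$ and~$A_\kappa$ for the resulting curve, function
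field and abelian variety. The covers given by torsion points of order prime
to~$p$ are tame along the bad sections, by Abhyankar's lemma. So their
geometric components are the same in characteristic~$p$ as in
characteristic zero \cite[Exp.~XIII]{SGA1}. In particular, the Galois orbits
of these points over~$K_\kappa$ are the $\Gamma$-orbits. Since
$b(\fn) \to \infty$, the variety~$A_\kappa$ has no isotrivial isogeny
factor, and its points of height zero are torsion.

We say that a torsion point has \emph{type}~$\fn$ if its prime-to-$p$ part
has annihilator~$\fn$.

\begin{proposition} \label{prop:degree}
  A torsion point of~$A_\kappa$ of type~$\fn$ whose $p$-part has
  order~$p^s$ has degree $\gg b(\fn)\, p^{2s}$ over~$K_\kappa$.
  In the borderline case, its degree is $\gg \Nm\fn^2 p^{3s}$.
\end{proposition}

For the second statement we need a lemma. In the borderline case,
$A_\kappa$ is ordinary. With $\cO_p = \cO_F \otimes \Z_p$, the Galois group
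acts on the geometric points of $p$-power order through a character~$\chi$
with values in~$\cO_p^\times$.

\begin{lemma} \label{lem:igusa}
  In the borderline case, the image under~$\chi$ of the absolute Galois
  group of~$K_\kappa$ is open.
\end{lemma}

\begin{proof}
  For an $\F_{q^f}$-point~$x$ of the base with ordinary fiber, let $u_x$ be
  the value of~$\chi$ at its Frobenius. Then $u_x$ and its
  conjugate~$\bar u_x$ over~$\Q_p$ are the two unit roots of Frobenius on
  the fiber. Under a fixed complex embedding they become
  $q^{f/2} \exp(\pm i\theta_x)$ and $q^{f/2} \exp(\pm i\theta'_x)$.

  The geometric monodromy group is $\SL_2 \times \SL_2$. So by Deligne
  \cite[\S3.5]{Del80}, the pairs $(\theta_x, \theta'_x)$ are equidistributed
  for the product of two Sato--Tate measures as $f \to \infty$. More
  precisely, the average of a nontrivial irreducible character is
  $O(q^{-f/2})$ times its degree, so the discrepancy decreases exponentially
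  in~$f$. It follows that $u_x$ takes exponentially many values, and that
  both $\bar u_x u_x$ and $\bar u_x/u_x$ take unboundedly many.

  Consider the quotients $w = u_x/u_y$, where $x$ and~$y$ belong to the
  same~$f$. They have bounded degree and Weil height~$O(f)$. By Northcott's
  theorem and a packing argument, a group of finite rank contains only
  polynomially many such numbers. Hence three of these quotients are
  multiplicatively independent.

  All $w$ lie in the image in question. If it is not open, then its
  logarithm lies in a line $\Q_p \alpha$, and $\log \bar w = \lambda \log w$
  with $\lambda = \bar\alpha/\alpha$. We use the $p$-adic six exponentials
  theorem~\cite{Ser}: if $x_1, x_2$ and $y_1, y_2, y_3$ are two
  $\Q$-linearly independent families and all $\exp(x_i y_j)$ converge, then
  one of these numbers is transcendental. It shows that $\lambda \in \Q$, so
  $\lambda = \pm 1$. But then $\bar w w^{\mp 1}$ is always one of the
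  finitely many roots of unity in~$\cO_p$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:degree}]
  Write the point as $x + y$, where $y$ is the $p$-part. The
  field~$K_\kappa(x)$ has degree at least~$b(\fn)$ and is unramified at the
  supersingular place. So the first claim follows from
  Lemma~\ref{lem:ramified}.

  In the borderline case, the commutator subgroup of the Galois group
  fixes~$y$. It acts on the prime-to-$p$ torsion through a fixed open
  subgroup of $\prod_{\ell \ne p} \SL_2(\cO_F \otimes \Z_\ell)$. Together
  with Lemma~\ref{lem:igusa}, this shows that the separable degree
  of~$x + y$ is $\gg \Nm\fn^2 p^{2s}$.

  To bound the inseparable degree, we uniformize~$A_\kappa$ at a bad place as
  the quotient of a split torus by a lattice~$\Lambda$. We may assume
  $s \ge 1$. Then $y$ lifts, over its local field of definition, to a
  point~$z$ with $z^{p^s} \in \Lambda \setminus \Lambda^p$. The valuation map
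  embeds~$\Lambda$ with finite index in~$\Z^2$. So some coordinate
  of~$z^{p^s}$ has a valuation that is divisible only by a bounded power
  of~$p$. The inseparable degree of~$y$ is therefore $\gg p^s$.
\end{proof}

\section{Points with torsion reduction} \label{sec:reduction}

We keep the assumptions and the prime of the preceding section. Let
$P \in A(\bar K)$ be a point of positive height and degree~$D$, and let $Z$
be the smooth projective curve with function field~$K(P)$.

We choose a complete discrete valuation ring $R \supset R_0$, with
algebraically closed residue field~$\kappa$, that is centered at our closed
point of~$\Spec R_0$ and is such that $Z$ and~$P$ are defined over its
fraction field. Let $\cZ \to \cB_R$ be a regular projective model of~$Z$.
By blowing up closed points, we can ensure that any given finite set of
points of~$A(K(P))$ defined over that field extends to morphisms
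$\cZ \to \cX$.

Write $\sum_C m_C C$ for the special fiber of~$\cZ$. We call a
component~$C$ \emph{dominant} if it maps onto~$B_\kappa$, and then we denote
its degree over~$B_\kappa$ by~$d_C$. Blowing up does not affect the dominant
components, and
\begin{equation} \label{eq:sum}
  \sum_{C \text{ dominant}} m_C d_C = D .
\end{equation}
On each dominant component, $P$ restricts to a point
$P_C \in A_\kappa(\kappa(C))$.

\begin{lemma} \label{lem:drop}
  We have $\delta(P_C) \le \delta(P)$ for every dominant component~$C$.
\end{lemma}

\begin{proof}
  For $n \ge 1$, the line bundle $(nP)^* H$ has nonnegative degree on every
  component. So its degree on~$C$ is at most its degree on~$Z$. Divide
  by~$n^2$, let $n \to \infty$, and use~\eqref{eq:naive}.
\end{proof}

The following proposition is the main step.

\begin{proposition} \label{prop:rigid}
  Assume that all $P_C$ are torsion points, and let $\fn$ be one of their
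  types. Let $D_\fn$ be the sum of $m_C d_C$ over the components with~$P_C$
  of type~$\fn$, and let $p^s$ be the largest order of the $p$-part of such
  a~$P_C$. Then
  \[ D_\fn^2 \ll p^{2s}\, \Nm\fn^{2/e}\, D\, \delta(P) . \]
\end{proposition}

\begin{proof}
  The lattice $p\fn$ has covering radius $\ll \Nm\fn^{1/e}$
  in~$F \otimes \R$. So there is $\beta \in \fn$ with $\beta \equiv 1 \bmod p$
  all of whose conjugates are $O(\Nm\fn^{1/e})$. It acts as an \'etale
  endomorphism of~$\cG_R$. The point $Q = p^s \beta P$ is nonzero and
  satisfies
  \begin{equation} \label{eq:hQ}
    \hh_{K(P)}(Q) \ll p^{2s}\, \Nm\fn^{2/e}\, \delta(P) .
  \end{equation}
  Let $O \subset \cX$ be the zero section. After blowing up, the scheme
  $Q^{-1}(O)$ is an effective divisor on~$\cZ$. It contains all dominant
  components of type~$\fn$. Let $E$ be the sum of those connected components
  of this divisor that contain one of them.

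  \smallskip
  \emph{Step 1. Every dominant component that meets~$E$ has type~$\fn$.}
  Take $s' \ge s$ such that $p^{s'}$ kills the $p$-parts of all~$P_C$.
  Let $\gamma$ run through a finite subset of~$\cO_F$ that contains
  generators of all the types that occur, and put
  $Q_\gamma = p^{s'} \gamma P$.

  The closed set $Q_\gamma^{-1}(O) \cap E$ is also open in~$E$. Indeed, near
  one of its points, $Q$ and~$Q_\gamma$ take values in~$\cG$ and satisfy
  $\beta Q_\gamma = p^{s'-s} \gamma Q$. So $Q_\gamma$ maps a neighborhood of
  this point in~$E$ into $\ker \beta$, and $O$ is open in~$\ker \beta$.

  On a dominant component~$C$, the point~$Q_\gamma$ is torsion of order prime
  to~$p$. It is therefore either zero or disjoint from~$O$, and it is zero
  exactly when $\gamma$ belongs to the type of~$P_C$. Hence all dominant
  components meeting a given connected component of~$E$ have the same type.

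  \smallskip
  \emph{Step 2. Negativity.}
  Since $\omega$ is ample on~$B_\kappa$, there is $c_1 > 0$, independent
  of~$\kappa$, such that every line bundle quotient of its pull-back to a
  cover of degree~$d$ has degree at least~$c_1 d$. If a component~$C$ is
  contained in~$E$, then $\cO(-E)|_C$ is a quotient of the pull-back
  of~$\omega$, the conormal bundle of~$O$. So $E \cdot C \le -c_1 d_C$ when
  $C$ is dominant, and $E \cdot C \le 0$ otherwise. The intersection number
  of~$E$ with the whole special fiber is its degree on~$Z$, which is
  nonnegative. Consequently,
  \begin{equation} \label{eq:flux}
    \sum_{C \not\subseteq E} m_C (E \cdot C) \ge c_1 D_\fn .
  \end{equation}

  \smallskip
  \emph{Step 3. Multiplication by~$p^k$.}
  Let $C$ contribute to~\eqref{eq:flux}. By Step~1 it is not dominant, so
  $Q$ maps it into a fiber~$\cX_b$ over a point of~$B_\kappa$. The image is
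  a curve through the origin of the semi-abelian variety~$\cG_b$, and the
  inverse image of the origin in~$C$ has degree at least~$E \cdot C$.

  Let $k \ge 0$. Multiplication by~$p^k$ is quasi-finite on~$\cG_b$ and
  pulls back the maximal ideal at the origin into its $p^k$-th power. So
  $p^k Q$ is nonconstant on~$C$, and its inverse image of the origin has
  degree at least $p^k (E \cdot C)$. Intersecting with a general hyperplane
  through the origin, we find that $(p^k Q)^* H$ has degree at least
  $p^k (E \cdot C)$ on the strict transform of~$C$ in any model to
  which $p^k Q$ extends. We sum over~$C$ and use \eqref{eq:flux}
  and~\eqref{eq:naive}. This gives
  \[ c_1 p^k D_\fn \le \deg_Z (p^k Q)^* H
                   \le p^{2k}\, \hh_{K(P)}(Q) + C_2 D \]
  with a constant~$C_2$.

  Take the least $k \ge 0$ with $c_1 p^k D_\fn \ge 2 C_2 D$. Then
  $p^k \ll D/D_\fn$, and we obtain $D_\fn^2 \ll D\, \hh_{K(P)}(Q)$.
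  The claim follows from~\eqref{eq:hQ}.
\end{proof}

\begin{proposition} \label{prop:simple}
  Let $A$ be as at the beginning of Section~\ref{sec:torsion}. If we are in
  the borderline case, or if $A$ has supersingular specializations, then $A$
  has the Lehmer property.
\end{proposition}

\begin{proof}
  We may assume that $\delta(P)$ is smaller than the constant that
  Theorem~\ref{thm:charp} gives for~$A_\kappa$. By Lemma~\ref{lem:drop}, all
  $P_C$ then have height zero, so they are torsion points. For each
  type~$\fn$, let $D_\fn$ and~$s$ be as in Proposition~\ref{prop:rigid}.
  By~\eqref{eq:sum}, we have $D = \sum_\fn D_\fn$.

  Outside the borderline case, we divide the inequality of
  Proposition~\ref{prop:rigid} by the bound $D_\fn \gg b(\fn)\, p^{2s}$
  from Proposition~\ref{prop:degree}. Summing over~$\fn$ gives
  \[ D \ll D\, \delta(P) \sum_\fn \frac{\Nm\fn^{2/e}}{b(\fn)} . \]
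  So $\delta(P) \gg 1$ by Lemma~\ref{lem:orbits}.

  In the borderline case, put $Y = (D\, \delta(P))^{1/2}$. The same two
  propositions give
  \[ \Nm\fn^2 p^{3s} \ll D_\fn \ll p^s\, \Nm\fn^{1/2}\, Y . \]
  Hence $p^{2s} \ll Y\, \Nm\fn^{-3/2}$. This implies both
  $\Nm\fn \ll Y^{2/3}$ and $D_\fn \ll Y^{3/2}\, \Nm\fn^{-1/4}$. Therefore
  \[ D \ll Y^{3/2} \sum_{\Nm\fn \ll Y^{2/3}} \Nm\fn^{-1/4}
       \ll Y^2 = D\, \delta(P) , \]
  and again $\delta(P) \gg 1$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:general} and~\ref{thm:main}]
  By Lemma~\ref{lem:formal}, we may extend~$K$ and consider each
  geometrically simple isogeny factor separately. Factors with potentially
  good reduction everywhere are covered by that lemma, and elliptic factors
  by Proposition~\ref{prop:elliptic}. If $A$ has supersingular
  specializations, then so do the remaining factors, and
  Proposition~\ref{prop:simple} applies to them. This proves
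  Theorem~\ref{thm:general}, and with it Theorem~\ref{thm:main}(a).

  For part~(b), it remains to consider a geometrically simple surface with
  $\End(A) \ne \Z$ and a place of bad semistable reduction. Its endomorphism
  algebra is a division algebra acting on the rational character group of
  the toric part, which has dimension at most~$2$. So it is a quadratic
  field. The constituents~$W_\tau$ then have dimension~$2$, which means that
  we are in the borderline case. We conclude by
  Proposition~\ref{prop:simple}.
\end{proof}

\begin{thebibliography}{DKSS23}

\bibitem[Abr96]{Abr}
D.~Abramovich, \emph{A linear lower bound on the gonality of modular curves},
Internat. Math. Res. Notices (1996), no.~20, 1005--1011.

\bibitem[And92]{And}
Y.~Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the
theorem of the fixed part}, Compositio Math. \textbf{82} (1992), 1--24.

\bibitem[BG06]{BG}
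E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine geometry},
Cambridge University Press, 2006.

\bibitem[Bos96]{Bost}
J.-B.~Bost, \emph{P\'eriodes et isog\'enies des vari\'et\'es ab\'eliennes sur
les corps de nombres}, S\'eminaire Bourbaki, Exp.~795, Ast\'erisque
\textbf{237} (1996), 115--161.

\bibitem[CD17]{CD}
F.~Catanese and M.~Dettweiler, \emph{Answer to a question by Fujita on
variation of Hodge structures}, Adv. Stud. Pure Math. \textbf{74} (2017),
73--102.

\bibitem[DH00]{DH}
S.~David and M.~Hindry, \emph{Minoration de la hauteur de N\'eron--Tate sur
les vari\'et\'es ab\'eliennes de type C.M.}, J. Reine Angew. Math.
\textbf{529} (2000), 1--74.

\bibitem[Del71]{Del71}
P.~Deligne, \emph{Th\'eorie de Hodge, II}, Publ. Math. IH\'ES \textbf{40}
(1971), 5--57.

\bibitem[Del79]{Del79}
P.~Deligne, \emph{Vari\'et\'es de Shimura: interpr\'etation modulaire, et
techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math.
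\textbf{33}, Part~2 (1979), 247--289.

\bibitem[Del80]{Del80}
P.~Deligne, \emph{La conjecture de Weil, II}, Publ. Math. IH\'ES \textbf{52}
(1980), 137--252.

\bibitem[DKSS23]{DKSS}
M.~Derickx, S.~Kamienny, W.~Stein, and M.~Stoll, \emph{Torsion points on
elliptic curves over number fields of small degree}, Algebra Number Theory
\textbf{17} (2023), 267--308; arXiv:1707.00364.

\bibitem[Dob79]{Dob}
E.~Dobrowolski, \emph{On a question of Lehmer and the number of irreducible
factors of a polynomial}, Acta Arith. \textbf{34} (1979), 391--401.

\bibitem[Elk87]{Elk}
N.~D. Elkies, \emph{The existence of infinitely many supersingular primes for
every elliptic curve over~$\Q$}, Invent. Math. \textbf{89} (1987), 561--567.

\bibitem[HS90]{HS}
M.~Hindry and J.~H. Silverman, \emph{On Lehmer's conjecture for elliptic
curves}, S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989, Progr. Math.
\textbf{91}, Birkh\"auser, 1990, 103--116.

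\bibitem[Kol87]{Kol}
J.~Koll\'ar, \emph{Subadditivity of the Kodaira dimension: fibers of general
type}, Adv. Stud. Pure Math. \textbf{10} (1987), 361--398.

\bibitem[Lan83]{Lang}
S.~Lang, \emph{Fundamentals of Diophantine geometry}, Springer, 1983.

\bibitem[Lau83]{Lau}
M.~Laurent, \emph{Minoration de la hauteur de N\'eron--Tate}, S\'eminaire de
Th\'eorie des Nombres, Paris 1981--82, Progr. Math. \textbf{38},
Birkh\"auser, 1983, 137--151.

\bibitem[LS24]{LS}
N.~Looper and J.~H. Silverman, \emph{A Lehmer-type height lower bound for
abelian surfaces over function fields}, Trans. Amer. Math. Soc. \textbf{377}
(2024).

\bibitem[LY26]{LY}
N.~Looper and J.~W. Yap, \emph{Uniform boundedness of small points on abelian
varieties over function fields}, arXiv:2603.23396 (2026).

\bibitem[Mel26]{Mel}
J.~Mello, \emph{An elliptic Lehmer bound of exponent one at a supersingular
prime}, arXiv:2611.32749 (2026).

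\bibitem[Nor87]{Nori}
M.~V. Nori, \emph{On subgroups of $\mathrm{GL}_n(\F_p)$}, Invent. Math.
\textbf{88} (1987), 257--275.

\bibitem[Ser66]{Ser}
J.-P.~Serre, \emph{D\'ependance d'exponentielles $p$-adiques}, S\'eminaire
Delange--Pisot--Poitou \textbf{7} (1965--66), Exp.~15.

\bibitem[SGA1]{SGA1}
A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental},
Lecture Notes in Math. \textbf{224}, Springer, 1971.

\bibitem[Sil24]{Sil}
J.~H. Silverman, \emph{A Lehmer-type lower bound for the canonical height on
elliptic curves over function fields}, J. Number Theory \textbf{262} (2024).

\end{thebibliography}

\end{document}
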